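\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\oR}{{\mathbb R}}
\newcommand{\oC}{{\mathbb C}}
\newcommand{\oB}{{\mathbb B}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Sab}{S^{\{b\}}_{\{a\}}}
\newcommand{\sab}{S^{(b)}_{(a)}}
\newcommand{\eab}{\breve{\mathcal E}^{\{b\}}_{(a)}}
\newcommand{\eabp}{\breve{\mathcal E}^{(b)}_{\{a\}}}

\begin{document}

\title[Geometric solvability criteria]{Geometric solvability criteria for
constant coefficient equations in any number of variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

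\subjclass[2020]{35E20, 32U05, 46F05, 14P10}
\keywords{real analytic solutions, continuous linear right inverse,
Phragm\'en-Lindel\"of conditions, limit cones, spaces of type $\mathscr E$}

\begin{abstract}
For every $n$, we characterize geometrically the constant coefficient operators
that are surjective on the real analytic functions on $\oR^n$, and those that
have a continuous linear right inverse on $C^\infty(\oR^n)$. Earlier
characterizations of this kind concern at most four variables. In each degree,
both classes of operators turn out to be semialgebraic. We also show that a right
inverse, if there is one, can be chosen to lose a fixed number of derivatives,
and that the same formula gives right inverses on Palamodov spaces of type
$\mathscr E$, including quasianalytic ones.
\end{abstract}

\maketitle

\section{Introduction}
\label{S1}

Every nonzero partial differential operator $P(D)$ with constant coefficients
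maps $C^\infty(\oR^n)$ onto itself. Two refinements of this theorem of Ehrenpreis
and Malgrange depend on $P$ in a delicate way. De Giorgi and
Cattabriga~\cite{DC} asked whether the equation
\begin{equation}
P(D)g=f
\label{1.1}
\end{equation}
has a real analytic solution on $\oR^n$ for every real analytic $f$. They proved
this for $n=2$, and Piccinini~\cite{Pi} found counterexamples for $n=3$.
L.~Schwartz asked when a solution of~\eqref{1.1} can be chosen to depend linearly
and continuously on $f\in C^\infty(\oR^n)$. This is possible for hyperbolic
operators, and Grothendieck showed that it is impossible for elliptic operators
in two or more variables. H\"ormander~\cite{H73} for the first question, and
Meise, Taylor, and Vogt~\cite{MTV90} for the second, proved that the answer is
positive exactly when the plurisubharmonic functions on a complex hypersurface
attached to $P$ obey an estimate of Phragm\'en-Lindel\"of type.

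Such a condition involves all plurisubharmonic functions, and the problem since
then has been to recognize it from the geometry of the hypersurface. This was
done for analytic solvability in three variables in~\cite{H73}, and for right
inverses in two variables in~\cite{MTV90}. Braun, Meise, and Taylor~\cite{BMT04}
derived necessary conditions in all dimensions by means of limit varieties, and
proved their sufficiency for curves and for surfaces in $\oC^3$. This settles
analytic solvability on $\oR^4$. They also treated right inverses on Gevrey
classes in three variables~\cite{BMT05}, and the classical Phragm\'en-Lindel\"of
theorem on algebraic surfaces~\cite{BMT06}. To our knowledge, no necessary and
sufficient geometric condition has been available in higher dimensions. Here we
show that two requirements give the answer for every $n$. First, each cone
obtained as a limit of real translations and dilations of the hypersurface must
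have Zariski dense real points. Second, each branch of the hypersurface in a ball
with real center must contain a real, or nearly real, point if it passes close to
the center. The two questions differ only in the hypersurface, the range of
scales, and the meaning of ``nearly real''.

In Section~\ref{S5}, we use the formula by which Soloviev~\cite{S} extends convolutors from
Gelfand-Shilov spaces to spaces of growing functions. A fixed test function
$f_0$, which need not have compact support, is moved to every point
$\xi\in\oR^n$. The part of $f$ seen through the window $f_0(\xi-\cdot)$
is estimated uniformly in $\xi$, and the parts are reassembled by integration.
Our solution operator is formula~(4.1) of~\cite{S}, with the convolutor replaced
by a fundamental solution that depends on $\xi$. The uniformity in $\xi$ that
this formula needs comes from a radial estimate on the hypersurface which is
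uniform in its center. That estimate is the main new step, and it also yields
analytic solvability. For one fixed center, radial estimates were proved
in~\cite{BMT03} with the help of the Sibony-Wong theorem~\cite{SW}, and we use
the same mechanism of complex lines through real points. What we add is that, as
seen from any real point, the hypersurface is close to a bounded number of cones,
each over its own range of scales, and that each range costs only a bounded
factor. No analysis of the singular set is then required.

Section~\ref{S2} recalls the Phragm\'en-Lindel\"of conditions and defines the two
geometric conditions. In Section~\ref{S3}, we prove that the latter are
necessary, by arguments close to those in~\cite{H73,MTV98,BMT04}.
Section~\ref{S4} establishes the uniform radial estimate. In Section~\ref{S5}, we
construct solution operators on $C^\infty(\oR^n)$ and on spaces of type
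$\mathscr E$. The main results are Theorems~\ref{T6.1} and~\ref{T6.2} in
Section~\ref{S6}, where we also prove semialgebraicity and work out an example.
Section~\ref{S7} comments on the scope of the results.

\section{Preliminaries and notation}
\label{S2}

Throughout, $n\ge2$, $D=-i\partial$, and $P$ is a complex polynomial of degree
$m\ge1$ with principal part $P_m$. Its zero set in $\oC^n$ is $V(P)$, and a
hypersurface is a set of this form. We write $y=\im z$. The open Euclidean ball
in $\oC^n$ is denoted by $\oB(x,r)$, and \emph{its center $x$ is always real}.
The letter $C$ stands for constants that may change from line to line.

A \emph{branch} of a hypersurface $V$ in a ball is an irreducible component of
their intersection, that is, the closure in the ball of a connected component of
the set of regular points. A function on an open subset of $V$ is called
plurisubharmonic (psh) if it is locally bounded above, is plurisubharmonic near
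the regular points, and at each singular point equals the upper limit of its
values at regular points. For example, a positive constant on one branch,
extended by zero, is psh. We consider three conditions on the psh functions $u$
on $V$.

\begin{itemize}
\item[(HPL)] $V$ is a cone, and there are $K,\delta>0$ such that
$u\le|y|+\delta|z|$ on $V$ and $u\le0$ on $V\cap\oR^n$ imply $u\le K|y|$.
\item[(PL)] There is $K>0$, and for each $\rho\ge1$ there is $C_\rho$, such that
$u\le|y|+O(\log(2+|z|))$ and $u\le\rho|y|$ imply
$u\le K|y|+C_\rho\log(2+|z|)$.
\item[(SPL)] There is $K>0$ such that $u\le|z|+o(|z|)$ on $V$ and $u\le0$ on
$V\cap\oR^n$ imply $u\le K|y|$.
\end{itemize}

The last condition says that the classical Phragm\'en-Lindel\"of theorem holds on
$V$ up to a constant. The first two are related to~\eqref{1.1} by the following
known results, where $\mathcal A(\oR^n)$ is the space of real analytic functions.

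\begin{theorem}\label{T2.1}
{\rm(a) (H\"ormander~\cite{H73}.)} The operator $P(D)$ is surjective on
$\mathcal A(\oR^n)$ if and only if $V(P_m)$ satisfies {\rm(HPL)}.

{\rm(b) (Meise, Taylor, Vogt~\cite{MTV90,MTV98}.)} The operator $P(D)$ has a
continuous linear right inverse on $C^\infty(\oR^n)$ if and only if it has one on
$\mathcal D'(\oR^n)$, and this holds if and only if $V(P)$ satisfies {\rm(PL)}.
\end{theorem}

Let $V=V(P)$ with $P$ squarefree, let $U\subset\oC^n$ be open, and let $h\ge0$.
We call a sequence $(x_j,r_j)$ in $\oR^n\times(0,\infty)$ \emph{admissible} for
$(U,h)$ if
\[
h/r_j\to0,\qquad \operatorname{dist}(x_j,\oC^n\setminus U)/r_j\to\infty ,
\]
the distance to the empty set being infinite. Suppose that for some numbers
$\kappa_j\in\oC$ we have coefficientwise convergence
\begin{equation}
\kappa_jP(x_j+r_jz)\to Q(z),
\label{2.1}
\end{equation}
where $Q$ is homogeneous and nonconstant. Then $V(Q)$ is called a \emph{limit
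cone} of $V$ along this sequence. By Hurwitz's theorem, it is the locally uniform
limit of the sets $(V-x_j)/r_j$. Our geometric conditions for the pair $(U,h)$
concern cones and branches.

\begin{itemize}
\item[(C)] In every limit cone of $V$ along an admissible sequence, the real
points are Zariski dense.
\item[(B)] There is $c>0$ such that, whenever $\oB(x,r)\subset U$, every branch
of $V$ in $\oB(x,r)$ that meets $\oB(x,cr)$ contains a point with $|y|\le h$.
\end{itemize}

The real points of $V(Q)$ are Zariski dense exactly when each irreducible factor
of $Q$ is a constant multiple of a real polynomial that changes sign
(\cite[Theorem~4.5.1]{BCR}).

Besides the Tarski-Seidenberg theorem, we use three facts from~\cite{BCR}. The
connected components of the members of a semialgebraic family form a
semialgebraic family, by Hardt's theorem. A semialgebraic family of nonempty sets
has a semialgebraic selection. A semialgebraic function of one variable grows at
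most polynomially at $+\infty$, and it is bounded there if it grows at most
logarithmically.

\section{Geometric consequences of the Phragm\'en-Lindel\"of conditions}
\label{S3}

In this section, $V$ satisfies one of the three conditions above. We set
$U=\oC^n\setminus\{0\}$ in the case (HPL), and $U=\oC^n$ otherwise. We set
$\omega(t)=\log(2+t)$ in the case (PL), and $\omega=0$ otherwise. The first step
is a standard localization by a Gaussian window.

\begin{lemma}\label{L3.1}
There is $K\ge1$, and for each $\rho\ge1$ there is $C_\rho$, with the following
property. If $\oB(x,r)\subset U$ and $u$ is psh on $V\cap\oB(x,r)$ with
$u\le\min(r,\rho|y|)$, then
\begin{equation}
u(z)\le K|z-x|+C_\rho\,\omega(|x|+r).
\label{3.1}
\end{equation}
\end{lemma}

\begin{proof}
The function
\[
G(z)=\log\bigl|e^{-(z-x)\cdot(z-x)/r}\bigr|=(2|y|^2-|z-x|^2)/r
\]
is pluriharmonic. It satisfies $-|z-x|\le G\le|y|$ in the ball and $G\le2|y|-r$
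on its boundary. Hence the function $v$ equal to $\max((u+G)/2,|y|)$ in the ball,
and to $|y|$ outside it, is psh on $V$. We have $v\le\rho|y|$ everywhere, and in
the ball
\[
v\le|y|+r/2,\qquad u\le2v+|z-x| .
\]
Applying (PL) or (SPL) to $v$ gives~\eqref{3.1}. In the case (HPL), we may assume
$\delta\le1$. If $r\le\delta|x|/2$, then $v\le|y|+\delta|z|$, and we conclude in
the same way. For an arbitrary $r\le|x|$, we apply this result to $\delta u/2$ in
$\oB(x,\delta r/2)$. Outside that ball, $u\le r\le2|z-x|/\delta$.
\end{proof}

\begin{proposition}\label{P3.2}
The hypersurface $V$ satisfies {\rm(B)} and {\rm(C)} for $(U,h)$, with $h=0$ in
the cases {\rm(HPL)} and {\rm(SPL)}, and with some $h>0$ in the case {\rm(PL)}.
\end{proposition}

\begin{proof}
Let $\rho=2K+2$ and $c=1/(4K+6)$. Let $W$ be a branch of $V$ in
$\oB(x,r)\subset U$, let $z_0\in W\cap\oB(x,cr)$, and put
$h_0=C_\rho\,\omega(|x|+r)$. Suppose that $z_k=x_k+iy_k\in W$ has been found and
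that $|y_k|>h_0$. Choose a branch $W_k\subset W$ of $V$ in
$\oB(x_k,(K+1)|y_k|)$ which contains $z_k$. If $|y|>|y_k|/2$ on $W_k$, then
Lemma~\ref{L3.1} applies to the function equal to $(K+1)|y_k|$ on $W_k$ and to
zero elsewhere. At $z_k$ it gives $|y_k|\le h_0$, which is false. So there is
$z_{k+1}\in W_k$ with $|y_{k+1}|\le|y_k|/2$. The radii decrease geometrically,
and all these balls lie in $\oB(x,(2K+3)cr)=\oB(x,r/2)$. The process therefore
either stops or converges to a real point of $W$. In both cases, $W$ contains a
point with $|y|\le h_0$.

This proves (B) when $\omega=0$. In the case (PL), let $\varphi(T)$ be the
supremum of $\inf_W|y|$ over all balls with $|x|+r\le T$ and all branches $W$
that meet $\oB(x,cr)$. This function is nondecreasing, semialgebraic, and
$O(\log T)$. Hence it is bounded, and (B) holds with any $h>\sup\varphi$.

Now let $Z=V(Q)$ be a limit cone along an admissible sequence. We may assume that
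\begin{equation}
\omega(|x_j|+r_j)/r_j\to0 .
\label{3.2}
\end{equation}
Indeed, in the case (PL), for each $s\ge1$ there are $x$, $r\ge s$, and $\kappa$
with $\|\kappa P(x+r\,\cdot)-Q\|\le1/s$. We select them semialgebraically in $s$.
Then $|x|+r$ grows at most polynomially, and the values $s=j$ give~\eqref{3.2}.

Suppose that a polynomial $g$ vanishes on $Z\cap\oR^n$ but not on $Z$, and
normalize it so that $|g|\le1$ on $\oB(0,1)$. Every irreducible component of $Z$
passes through the origin, so there is $z_0\in Z$ with $|z_0|<1/(2K)$ and
$g(z_0)\ne0$. For small $\sigma>0$, the continuous psh function
$u=\max(0,1+\sigma\log|g|)$ satisfies $u(z_0)>1/2$. It vanishes near
$Z\cap\oR^n$. Let $V_j=(V-x_j)/r_j$. By compactness, there is $\rho$ such that
$u\le\min(1,\rho|y|)$ on $V_j\cap\oB(0,1)$ for all large $j$. We apply
Lemma~\ref{L3.1} to $r_ju((z-x_j)/r_j)$ and take points of $V_j$ tending to
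$z_0$. In view of~\eqref{3.2}, this gives $u(z_0)\le K|z_0|<1/2$, a
contradiction.
\end{proof}

\section{A radial estimate that is uniform in the center}
\label{S4}

We need two lemmas. The first is an elementary estimate of harmonic measure.

\begin{lemma}\label{L4.1}
Let $\phi$ be subharmonic near the annulus $\alpha\le|t|\le\beta$ in $\oC$, and
nonpositive at its real points. If $M_\alpha,M_\beta\ge0$ bound $\phi$ from above
on the two boundary circles, then
\[
\phi(t)\le2M_\alpha\,\alpha/|t|+2M_\beta\,|t|/\beta .
\]
For the disc $|t|\le\beta$, the same holds without the first term.
\end{lemma}

\begin{proof}
The function $\chi(t)=\frac2\pi\bigl|\arg\frac{1+t}{1-t}\bigr|$ is harmonic in
the upper and lower halves of the unit disc and equals $1$ on their open boundary
arcs. It satisfies $\chi(t)\le\frac4\pi\arctan|t|\le2|t|$. By the maximum
principle, $\phi(t)\le M_\alpha\chi(\alpha/t)+M_\beta\chi(t/\beta)$.
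\end{proof}

The second lemma is a Liouville theorem of the Sibony-Wong type~\cite{SW}. Write
$z=(z',z_n)$, and let $Q$ be a nonconstant homogeneous polynomial with
$Q(0,1)\ne0$. Let $\Theta(z')$ be a nonconstant homogeneous polynomial divisible
by the discriminant in $z_n$ of the squarefree part of $Q$. Then
\begin{equation}
Z^\circ=\{z\in V(Q)\colon\Theta(z')\ne0\}
\label{4.1}
\end{equation}
is a finite unbranched covering of $\{\Theta\ne0\}$. Its connected components are
Zariski open subsets of the irreducible components of $V(Q)$, and they are
invariant under multiplication by $\oC^*$.

\begin{lemma}\label{L4.2}
Let $v\ge0$ be psh on a connected component $Z_1$ of $Z^\circ$ and bounded on
bounded sets. If $v$ vanishes on a nonpluripolar $\oC^*$-invariant subset of
$Z_1$, then $v=0$.
\end{lemma}

\begin{proof}
Put $M(z,s)=\max_{|t|=e^s}v(tz)$. By Kiselman's minimum principle~\cite{Ki}, for
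each $\varepsilon>0$ the function $\inf_{s\in\oR}(M(z,s)-\varepsilon s)$ is psh
on $Z_1$ or identically $-\infty$. It equals $-\infty$ on a nonpluripolar set,
hence everywhere. So the nonnegative convex function $M(z,\cdot)$ has no slope
greater than $\varepsilon$. As $\varepsilon$ is arbitrary, it is nonincreasing,
and therefore $v$ is bounded on $Z_1$. The maximum of $v$ over the fibers of
$z\mapsto z'$ extends to a bounded psh function on $\oC^{n-1}$, which must be
constant. Thus $v$ attains its supremum. It is then constant, and the constant is
zero.
\end{proof}

\begin{theorem}\label{T4.3}
Let $V$ satisfy {\rm(B)} and {\rm(C)} for $(U,h)$. There is $K\ge1$ with the
following property. If $\oB(x,R)\subset U$, and $u$ is psh on $V\cap\oB(x,R)$
with $u\le R$ everywhere and $u\le0$ where $|y|\le Kh$, then
\begin{equation}
u(z)\le K(|z-x|+h).
\label{4.2}
\end{equation}
\end{theorem}

\begin{proof}
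Let $V=V(P)$ with $P$ squarefree. Fix a finite set $\mathcal N$ of real unit
vectors $N$ with $P_m(N)\ne0$, such that no nonzero homogeneous polynomial of
degree at most $m$ vanishes on $\mathcal N$. Let $\Delta_N(z)$ be the
discriminant of $\tau\mapsto P(z+\tau N)$. It is a nonzero polynomial, invariant
under translations along $N$. Let $\mathcal F$ consist of $P$ and all the
$\Delta_N$. For $F\in\mathcal F$ and $x\in\oR^n$, we expand
\[
F(x+z)=\sum_kF_{x,k}(z)
\]
in homogeneous polynomials. The index $k$ that maximizes $r^k\|F_{x,k}\|$ is
nondecreasing in $r$. Hence $(0,\infty)$ splits into at most
$L=1+\sum_{F\in\mathcal F}\deg F$ intervals, on each of which every
$F\in\mathcal F$ has a fixed maximizing index. The intervals depend on $x$, but
$L$ does not.

\emph{Step 1: choice of a range of scales.} Suppose that the assertion fails for
every $K=j$, with data $x_j$, $R_j$, $u_j$, $z_j$. We may assume $u_j\ge0$. Put
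\[
\mu_j(r)=r^{-1}\sup\{u_j(z)\colon z\in V\cap\oB(x_j,r)\},\qquad s_j=u_j(z_j)/j .
\]
Then $|z_j-x_j|+h<s_j\le R_j$, so that $\mu_j(s_j)\ge j$, while $\mu_j(R_j)\le1$.
Moreover,
\begin{equation}
\mu_j(r)/\mu_j(r')\le r'/r\qquad\text{for } s_j\le r\le r'\le R_j .
\label{4.3}
\end{equation}
Let $\lambda_j=j^{1/(3L)}$. The above intervals for $x=x_j$ divide $[s_j,R_j]$
into at most $L$ parts, and one of them, say $[p_j,q_j]$, has
$\mu_j(p_j)/\mu_j(q_j)\ge\lambda_j^3$. By~\eqref{4.3}, the interval
$I_j=[\lambda_jp_j,q_j/\lambda_j]$ is nonempty, and $\mu_j$ drops by a factor of
at least $\lambda_j$ between its endpoints. Choose $r_j\in I_j$ with
$\mu_j(r_j)\ge\frac12\sup_{I_j}\mu_j$, and write the right endpoint of $I_j$ as
$T_jr_j$. Then $T_j\ge\lambda_j/2$, again by~\eqref{4.3}. Since
$\lambda_jh\le r_j\le R_j/\lambda_j$, the sequence $(x_j,r_j)$ is admissible.

On $V_j=(V-x_j)/r_j$, consider $v_j(z)=u_j(x_j+r_jz)/(r_j\mu_j(r_j))$. By
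construction,
\begin{equation}
\sup_{|z|<1}v_j=1,\qquad \sup_{|z|<r}v_j\le2r\quad(1\le r\le T_j),\qquad
\sup_{|z|<T_j}v_j\le\frac{2T_j}{\lambda_j}.
\label{4.4}
\end{equation}
For $r\in I_j$ and $F\in\mathcal F$, the maximal term $r^k\|F_{x_j,k}\|$ exceeds
each of the others by a factor of at least $\lambda_j$. After passing to a
subsequence, $k$ does not depend on $j$, and there is a nonzero homogeneous
polynomial $F^\circ$ such that
\begin{equation}
\frac{F(x_j+r_jtz)}{(r_jt)^k\|F_{x_j,k}\|}\to F^\circ(z)\qquad
\text{uniformly in } t\in\oC,\ 1\le|t|\le T_j .
\label{4.5}
\end{equation}
The polynomial $Q=P^\circ$ is nonconstant, because $V_j$ meets the unit ball.
Thus $Z=V(Q)$ is a limit cone, and its real points are Zariski dense by (C).

\emph{Step 2: the limit function.} Choose $N\in\mathcal N$ with $Q(N)\ne0$, and
real orthonormal coordinates in which $N=(0,1)$. Define $Z^\circ$
by~\eqref{4.1}, taking $\Theta$ divisible also by $\Delta_N^\circ$. Near any
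point of $Z^\circ$ and for large $j$, the set $V_j$ consists of finitely many
disjoint holomorphic graphs over $z'$, which converge to the sheet of $Z^\circ$
through that point. Let $\tilde v_j$ be the maximum of $v_j$ over these graphs,
regarded as a function on the sheet. On any relatively compact open subset of
$Z^\circ$, it is defined and psh for large $j$. Let $v$ be the upper
semicontinuous regularization of $\limsup\tilde v_j$. It is psh on $Z^\circ$, and
$0\le v\le2(1+|z|)$ by~\eqref{4.4}. We shall prove that $v=0$.

Each connected component $Z_1$ of $Z^\circ$ contains a real point $a$, and we may
take $|a|<1$. Let $\Omega$ be a small ball in $\oC^{n-1}$ centered at $a'$, and
let $2\Omega$ and $\frac12\Omega$ be the concentric balls of double and half the
radius. Near the closure of $2\Omega$, we have $\Theta\ne0$, and the sheet of
$Z_1$ through $a$ is the graph of a holomorphic function $f$. Since $Z$ is
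invariant under conjugation, $f$ is real at real points. If $\Omega$ and
$\sigma>0$ are small, the closure of
\[
\mathcal O=\{(\zeta,w)\colon\zeta\in2\Omega,\ |w-f(\zeta)|<\sigma\}
\]
lies in $\oB(0,1)$ and meets $Z$ only in this graph. By~\eqref{4.5} for $P$ and
$\Delta_N$, if $j$ is large and $1\le|t|\le T_j$, then $t^{-1}V_j\cap\mathcal O$
is a disjoint union of graphs of holomorphic functions $g$ on $2\Omega$. Locally
they depend holomorphically on $t$, and they tend to $f$ uniformly in $t$ and
$\zeta$. Hence
\[
\phi_j(t,\zeta)=\max_gv_j(t\zeta,tg(\zeta))
\]
is psh for $1<|t|<T_j$ and $\zeta\in2\Omega$, and $\phi_j\le2|t|$.

\emph{Step 3: $\phi_j(t,b)=0$ for large $j$, real $t$, and real
$b\in\overline\Omega$.} On a fixed ball slightly larger than $\Omega$, the Cauchy
inequalities give $|\nabla g|\le C_0$. At the real points of that ball, they give
$|\im\nabla g|\le\varepsilon_j$, where $\varepsilon_j\to0$. These bounds are
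uniform in $t$ and $g$. For real $t$, the set $t^{-1}V_j$ is the image of $V$
under a real similarity. So it satisfies (B) for the balls contained in
$\oB(0,1)$, with the same $c$ and with $h'=h/(r_j|t|)$ in place of $h$.

Let $\eta=|\im g(b)|$, and suppose that $\eta>0$. As $\eta\to0$ uniformly, the
ball of radius $2\eta/c$ about the real point $(b,\re g(b))$ lies in
$\mathcal O$ for large $j$. The branch through $(b,g(b))$ in this ball is
contained in the graph of $g$, and it meets the concentric ball of radius
$2\eta$. By (B), it contains a point $(\zeta,g(\zeta))$ whose imaginary part has
norm at most $h'$. Comparing the values of $\im g$ at $\zeta$, $\re\zeta$, and
$b$, we find
\[
\eta\le h'+C_0h'+2\varepsilon_j\eta/c .
\]
Thus $\eta\le2(1+C_0)h'$ for large $j$, and this is trivially true if $\eta=0$.
The point $x_j+r_jt(b,g(b))$ of $V$ therefore has $|y|\le2(1+C_0)h\le jh$, and
$u_j$ vanishes there.

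\emph{Step 4: the contradiction.} We apply Lemma~\ref{L4.1} to
$\phi_j(\cdot,b)$ on the annulus $2\le|t|\le T_j/2$. Together with~\eqref{4.4},
it gives
\[
\phi_j(t,b)\le16/|t|+8|t|/\lambda_j ,\qquad b\in\overline\Omega\cap\oR^{n-1}.
\]
Now fix $t$, and apply the disc case of that lemma on the lines
$\re\zeta+\oC\im\zeta$. For $\zeta\in\frac12\Omega$, we obtain
\[
\phi_j(t,\zeta)\le16/|t|+8|t|/\lambda_j+C|t|\,|\im\zeta| .
\]
For large $j$, the left-hand side is $\tilde v_j(t\zeta,tf(\zeta))$, and $\zeta$
is a local coordinate on $Z_1$. Hence $v(tb,tf(b))\le16/|t|$ for real
$b\in\frac12\Omega$ and $|t|\ge2$. This subharmonic function of $t\in\oC^*$ is
bounded near $t=0$, so it vanishes by the maximum principle. A real ball is not
pluripolar, and Lemma~\ref{L4.2} shows that $v=0$ on $Z_1$. Consequently,
$\tilde v_j\to0$ at every point of $Z^\circ$.

Choose $C_1>1$ such that $|z_n|<C_1$ on $Z\cap\{|z'|\le2\}$. For $|z'|<2$, let
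$\Phi_j(z')$ be the maximum of $v_j$ over the points $(z',w)\in V_j$ with
$|w|<C_1$. For large $j$, these functions are uniformly bounded, and they are psh
outside the zeros of $\Delta_N(x_j+r_jz)$. We extend them as psh functions across
those zeros. They tend to zero almost everywhere. By the mean value inequality,
they tend to zero uniformly for $|z'|<1$. Now
$v_j\le\sup_{|z'|<1}\Phi_j$ holds on $V_j\cap\oB(0,1)$ outside a nowhere dense
analytic subset, and hence on all of $V_j\cap\oB(0,1)$. This contradicts the
first relation in~\eqref{4.4}.
\end{proof}

\section{Solution operators on the spaces of type $\mathscr E$}
\label{S5}

In this section, $V=V(P)$ satisfies (B) and (C) for $(\oC^n,h)$. The relation
between right inverses and fundamental solutions with large holes in their
supports is due to Meise, Taylor, and Vogt~\cite{MTV90}. Theorem~\ref{T4.3}
provides such solutions with a fixed order and with exponential bounds.

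We use the extension theorem underlying the Ehrenpreis-Palamodov fundamental
principle (see~\cite[Sect.~15.3]{H2}) in the following form. For squarefree $P$,
there are $C$ and $\nu$ such that, if $s\ge1$ and an entire function $F$
satisfies $|F|\le e^{s|y|}$ on $V(P)$, then
\begin{equation}
F=F_1+PF_2,\qquad |F_1(z)|\le e^{Cs}(1+|z|)^\nu e^{s|y|}\quad(z\in\oC^n),
\label{5.1}
\end{equation}
with entire $F_1$ and $F_2$. The factor $e^{Cs}$ records how the usual constant
depends on the weight $s|y|$. Local extensions on balls of bounded radius are
patched by the $L^2$ estimate for $\bar\partial$, whose constant is the same for
all psh weights, so only the oscillation of the weight on such balls enters.

\begin{lemma}\label{L5.1}
Let $P$ be squarefree. There are fundamental solutions $E_\xi$ of $P(D)$,
$\xi\in\oR^n$, and constants $C$, $l$ such that
\begin{equation}
|\langle E_\xi,\varphi\rangle|\le Ce^{C|\xi|}
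\sup\bigl\{e^{C|t|}|\partial^\alpha\varphi(t)|\colon|\alpha|\le l,\
|\xi|\le C(1+|t+\xi|)\bigr\}
\label{5.2}
\end{equation}
for all $\varphi\in C_0^\infty(\oR^n)$. The map $\xi\mapsto E_\xi$ can be taken
constant on the unit cubes of a lattice.
\end{lemma}

\begin{proof}
Let $K$ be the constant of Theorem~\ref{T4.3}. Put
\[
\widehat\psi(z)=\int e^{it\cdot z}\psi(t)\,dt,\qquad
p(\psi)=\sup\{|\widehat\psi(z)|\colon z\in V,\ |y|\le Kh\}.
\]
This seminorm vanishes on the range of $P(-D)$. Let $|\xi|$ be large, let
$s=|\xi|/(4K)$, and let $\psi\in C_0^\infty$ be supported in $|t+\xi|<s$, with
$p(\psi)\le1$. The function $F(z)=e^{i\xi\cdot z}\widehat\psi(z)$ is
$O(e^{s|y|})$. So Theorem~\ref{T4.3} applies to $(\log|F|-Kh|\xi|)/(2s)$ in every
sufficiently large ball centered at $\re z$, and it yields
\[
|F(z)|\le e^{C|\xi|}e^{|\xi||y|/2},\qquad z\in V .
\]
By~\eqref{5.1} and the Paley-Wiener-Schwartz theorem, $\psi=\psi_1+P(-D)\psi_2$,
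where the distributions $\psi_1$, $\psi_2$ are supported in $|t+\xi|\le|\xi|/2$
and $|\widehat\psi_1(x)|\le e^{C|\xi|}(1+|x|)^\nu$ for real $x$. Let $g$ be a
fixed function whose derivatives up to order $\nu+n+1$ are continuous and
polynomially bounded, and which satisfies $P(D)g=0$ for $|t|>1$. Regularizing
$g$, we see that $\langle g,\psi\rangle=\langle\psi_1,g\rangle$. A cutoff and
Parseval's formula then give
\begin{equation}
|\langle g,\psi\rangle|\le e^{C|\xi|}p(\psi)
\label{5.3}
\end{equation}
for all test functions $\psi$ supported in $|t+\xi|<s$.

Let $E$ be a tempered fundamental solution~\cite{H58}, and let
$J=(1+D\cdot D)^k$ with $k$ large. Convolving $E$ with a parametrix of $J$
supported in the unit ball, we write $E=Jg_1+g_2$, where $g_1$ and $g_2$ have the
properties required of $g$. By~\eqref{5.3} and the Hahn-Banach theorem, there is
a linear form $G_\xi$ on $C_0^\infty(\oR^n)$ which agrees with $E$ on
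$|t+\xi|<s$ and satisfies
\[
|\langle G_\xi,\varphi\rangle|\le e^{C|\xi|}\bigl(p(J\varphi)+p(\varphi)\bigr)
\le Ce^{C|\xi|}\sup_{t,\,|\alpha|\le2k}e^{(Kh+1)|t|}|\partial^\alpha\varphi(t)| .
\]
The first inequality shows that $P(D)G_\xi=0$. Thus $E_\xi=E-G_\xi$ is a
fundamental solution vanishing for $|t+\xi|<s$. Multiplying $\varphi$ by a cutoff
that vanishes for $|t+\xi|\le s/2$, we obtain~\eqref{5.2}. For bounded $\xi$, we
take $E_\xi=E$. Replacing $\xi$ by a nearby lattice point only changes $C$.
\end{proof}

We recall the spaces considered in~\cite{S}. Let $(a_k)$ and $(b_k)$ be
nondecreasing logarithmically convex sequences with $a_0=b_0=1$. Assume that
$a_{j+k}\le CH^{j+k}a_ja_k$, and likewise for $b$. The function
$w_a(t)=\sup_kt^k/a_k$ is nondecreasing, and $1\le w_a(t)^2\le Cw_a(Ht)$. Set
\[
\|f\|_{A,B}=\sup_{x,\beta}
\frac{w_a(|x|/A)|\partial^\beta f(x)|}{B^{|\beta|}b_{|\beta|}},\qquad
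\|f\|^A_B=\sup_{x,\beta}
\frac{|\partial^\beta f(x)|}{w_a(|x|/A)B^{|\beta|}b_{|\beta|}} .
\]
The Gelfand-Shilov spaces $\Sab$ and $\sab$ consist of the functions whose first
norm is finite for some, respectively all, $A,B>0$. The second norm defines
Banach spaces $\mathcal E^{b,B}_{a,A}$ and the Palamodov spaces
\[
\eab=\bigcup_B\bigcap_A\mathcal E^{b,B}_{a,A},\qquad
\eabp=\bigcup_A\bigcap_B\mathcal E^{b,B}_{a,A},
\]
which carry their natural projective and inductive limit topologies.

\begin{theorem}\label{T5.2}
{\rm(a)} The operator $P(D)$ has a linear right inverse $\mathcal R$ on
$C^\infty(\oR^n)$ such that, with $C$ and $l$ independent of $\beta$,
\begin{equation}
|\partial^\beta\mathcal Rf(x)|\le C_\beta e^{C|x|}
\sup\{|\partial^\alpha f(\eta)|\colon|\alpha|\le|\beta|+l,\ |\eta|\le C(1+|x|)\}.
\label{5.4}
\end{equation}

{\rm(b)} Suppose that $w_a$ is finite and grows faster than every exponential. If
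$\Sab$ is nontrivial, then $P(D)$ has a continuous linear right inverse on
$\eab$. If $\sab$ is nontrivial, then it has one on $\eabp$.
\end{theorem}

\begin{proof}
We may assume that $P$ is squarefree. Indeed, if $P_0$ is its squarefree part,
then $P_0^m=PP_1$ for a polynomial $P_1$, and a right inverse $\mathcal R_0$ of
$P_0(D)$ gives the right inverse $P_1(D)\mathcal R_0^m$ of $P(D)$, with the same
properties. Choose $f_0$ with $\int f_0=1$ in $C_0^\infty$, $\Sab$, or $\sab$,
according to the case. Following~\cite[formula~(4.1)]{S}, we set
\begin{equation}
\mathcal Rf=\int_{\oR^n}E_\xi*f_\xi\,d\xi,\qquad
f_\xi(\eta)=f(\eta)f_0(\xi-\eta).
\label{5.5}
\end{equation}
The functionals $E_\xi$ extend by continuity to functions whose derivatives
decrease faster than every exponential. We apply~\eqref{5.2} to
$\varphi(t)=\partial^\beta f_\xi(x-t)$, and put $\eta=x-t$ and $\zeta=\xi-\eta$.
Then $t+\xi=x+\zeta$. On the set over which the supremum is taken, $|\xi|$,
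$|t|$, and $|\eta|$ are therefore all $O(1+|x|+|\zeta|)$. It follows that
\begin{equation}
|\partial^\beta(E_\xi*f_\xi)(x)|\le Ce^{-|\xi|}
\sup e^{C(|x|+|\zeta|)}|\partial^{\alpha+\beta}f_\xi(\eta)|,
\label{5.6}
\end{equation}
where the supremum is over $|\alpha|\le l$ and those $\eta$ for which
$|\eta|\le C(1+|x|+|\zeta|)$. If $f_0$ has compact support, then $\zeta$ is
bounded, and integration over $\xi$ gives~\eqref{5.4}.

In case (b), the Leibniz rule gives
\[
|\partial^{\alpha+\beta}f_\xi(\eta)|\le\|f\|^A_B\|f_0\|_{A_0,B_0}
(B+B_0)^{|\alpha+\beta|}b_{|\alpha+\beta|}\frac{w_a(|\eta|/A)}{w_a(|\zeta|/A_0)} .
\]
By the properties of $w_a$, there is $C'$, independent of $A$, such that
\[
e^{C(|x|+|\zeta|)}w_a(|\eta|/A)\le C_A\,w_a(C'|x|/A)\,w_a(C'|\zeta|/A)
\]
for all $\eta$ occurring in~\eqref{5.6}. If $A\ge C'A_0$, the last factor is
absorbed by the decay of the window, and we obtain
\[
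\|\mathcal Rf\|^{A/C'}_{H(B+B_0)}\le C_{A,B,B_0}\|f\|^A_B\|f_0\|_{A_0,B_0}.
\]
For $f_0\in\Sab$, we fix $A_0$, $B_0$ and let $A\to\infty$. For $f_0\in\sab$, we
take $A_0=A/C'$ and let $B,B_0\to0$. This proves the continuity on $\eab$ and on
$\eabp$. In all cases, \eqref{5.6} permits differentiation under the integral
sign, and $P(D)\mathcal Rf=\int f_\xi\,d\xi=f$.
\end{proof}

\section{Characterization of analytic solvability and of the existence of right inverses}
\label{S6}

We now write out (B) and (C) for the three pairs $(U,h)$ of Section~\ref{S3}.

\begin{theorem}\label{T6.1}
The operator $P(D)$ is surjective on $\mathcal A(\oR^n)$ if and only if the cone
$V(P_m)$ has the following two properties.
\begin{enumerate}
\item In every limit cone of $V(P_m)$ along a sequence with $|x_j|/r_j\to\infty$,
the real points are Zariski dense.
\item There is $c>0$ such that, for $x\in\oR^n$ and $0<r\le|x|$, every branch of
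$V(P_m)$ in $\oB(x,r)$ that meets $\oB(x,cr)$ contains a real point.
\end{enumerate}
\end{theorem}

\begin{proof}
These are (C) and (B) for $(\oC^n\setminus\{0\},0)$. They are necessary by
Theorem~\ref{T2.1}(a) and Proposition~\ref{P3.2}. For the converse, we verify
(HPL) with $\delta=1$. Let $u\le|y|+|z|$ on $V(P_m)$, let $u\le0$ at its real
points, and let $z=x+iy\in V(P_m)$. If $|y|\ge|x|$, then $u(z)\le3|y|$. Otherwise
$z\in\oB(x,|x|)$, and $u\le3|x|$ in this ball. Theorem~\ref{T4.3} applied to
$u/3$ gives $u(z)\le3K|y|$. It remains to use Theorem~\ref{T2.1}(a).
\end{proof}

\begin{theorem}\label{T6.2}
The operator $P(D)$ has a continuous linear right inverse on $C^\infty(\oR^n)$,
or equivalently on $\mathcal D'(\oR^n)$, if and only if $V(P)$ has the following
two properties.
\begin{enumerate}
\item In every limit cone of $V(P)$ along a sequence with $r_j\to\infty$, the
real points are Zariski dense.
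\item There are $c,h>0$ such that, for $x\in\oR^n$ and $r>0$, every branch of
$V(P)$ in $\oB(x,r)$ that meets $\oB(x,cr)$ contains a point with $|\im z|\le h$.
\end{enumerate}
In that case, there is a right inverse satisfying~\eqref{5.4}.
\end{theorem}

\begin{proof}
These are (C) and (B) for $(\oC^n,h)$ with $h>0$. They are necessary by
Theorem~\ref{T2.1}(b) and Proposition~\ref{P3.2}, and sufficient by
Theorem~\ref{T5.2}(a).
\end{proof}

The existence of a right inverse, without the bound~\eqref{5.4}, also follows
from Theorem~\ref{T2.1}(b). Indeed, if $u$ satisfies the hypotheses of (PL), then
Theorem~\ref{T4.3} applies to $(u-\rho Kh)/2$ in large balls centered at $\re z$,
and it gives $u\le2K|y|+(2+\rho)Kh$. In particular, the logarithm in the
conclusion of (PL) can always be replaced by a constant. The same argument with
$h=0$, together with Proposition~\ref{P3.2}, proves the next statement.

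\begin{corollary}\label{C6.3}
A hypersurface satisfies {\rm(SPL)} if and only if it satisfies {\rm(B)} and
{\rm(C)} for $(\oC^n,0)$.
\end{corollary}

\begin{corollary}\label{C6.4}
Fix $n$ and $m$. The polynomials of degree $m$ for which $P(D)$ is surjective on
$\mathcal A(\oR^n)$ form a semialgebraic set. So do those for which $P(D)$ has a
continuous linear right inverse on $C^\infty(\oR^n)$.
\end{corollary}

\begin{proof}
Factorization, irreducibility, and change of sign of polynomials of bounded
degree are expressed by first-order formulas in the real and imaginary parts of
the coefficients. The same is true of the statement that $Q$ is a
limit~\eqref{2.1} along an admissible sequence. Hence (C) is a first-order
condition. The regular parts of $V\cap\oB(x,r)$ form a semialgebraic family with
parameters $P$, $x$, $r$. So do their connected components, and hence (B) is also
a first-order condition. The Tarski-Seidenberg theorem completes the proof.
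\end{proof}

\begin{remark}\label{R6.5}
As an illustration, let $P=\det$ on the space of $k\times k$ matrices, with the
Hilbert-Schmidt norm. For a unit vector $e\in\oC^k$, the distance from a real
matrix $x$ to the subspace $\{z\colon ze=0\}$ is $|xe|$. The set of lines $[e]$
with $|xe|<r$, if nonempty, is connected and contains a real line, spanned by an
eigenvector of $x^Tx$ with the least eigenvalue. Hence $V(P)\cap\oB(x,r)$, if
nonempty, contains a real point and is the image of the connected manifold
$\{(z,[e])\colon ze=0,\ z\in\oB(x,r)\}$. It is therefore irreducible, and (B)
holds with $h=0$.

By the singular value decomposition of $x_j$, every nonconstant
limit~\eqref{2.1} is, after real orthogonal changes of rows and columns, a
multiple of $\det(d+z'')$. Here $z''$ is a principal submatrix and $d$ is a
constant matrix. If this limit is homogeneous, it is a multiple of $\det z''$,
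which is irreducible and changes sign. So (C) holds as well. Thus the Cayley
operator $\det(\partial/\partial x_{ij})$ is surjective on
$\mathcal A(\oR^{k\times k})$ and has a continuous linear right inverse on
$C^\infty(\oR^{k\times k})$ for every $k\ge2$.
\end{remark}

\section{Concluding remarks}
\label{S7}

Neither condition in Theorem~\ref{T6.2} can be dropped. For $z_1^2+z_2^2$ in two
variables, a branch that meets $\oB(x,r/2)$ contains the origin, so (B) holds,
whereas (C) fails. For $z_1^2+z_2$, the only limit cone with $r_j\to\infty$ is
the line $z_1=0$, so (C) holds. But (B) fails in the balls with center $(0,r)$
and radius $r/2$, where $|\im z_1|$ is of order $\sqrt r$. Condition (C) is
H\"ormander's dimension condition~\cite{H73}, imposed at all scales. Condition
(B) plays the part of G\aa rding's condition for hyperbolicity, with no
distinguished direction.

The proof of Theorem~\ref{T4.3} uses the algebraic nature of $V$ to bound the
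number of ranges of scales independently of the center. Within one range, the
same real directions serve at every scale, which is why the losses do not
accumulate. The constant $K$ is obtained by compactness and is not explicit. For
this reason, our results concern the whole space $\oR^n$ and give no
characterization for general convex domains, where the precise constants in the
Phragm\'en-Lindel\"of estimates matter. We have also not treated overdetermined
systems, which lead to varieties of higher codimension.

\begin{thebibliography}{99}

\bibitem{BCR} J.~Bochnak, M.~Coste, M.-F.~Roy, \emph{Real Algebraic Geometry},
Springer, Berlin, 1998.

\bibitem{BMT03} R.~W.~Braun, R.~Meise, B.~A.~Taylor, Local radial
Phragm\'en-Lindel\"of estimates for plurisubharmonic functions on analytic
varieties, Proc. Amer. Math. Soc. \textbf{131} (2003), 2423--2433.

\bibitem{BMT04} R.~W.~Braun, R.~Meise, B.~A.~Taylor, The geometry of analytic
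varieties satisfying the local Phragm\'en-Lindel\"of condition and a geometric
characterization of the partial differential operators that are surjective on
$\mathcal A(\oR^4)$, Trans. Amer. Math. Soc. \textbf{356} (2004), 1315--1383.

\bibitem{BMT05} R.~W.~Braun, R.~Meise, B.~A.~Taylor, Characterization of the
linear partial differential equations that admit solution operators on Gevrey
classes, J. Reine Angew. Math. \textbf{588} (2005), 169--220.

\bibitem{BMT06} R.~W.~Braun, R.~Meise, B.~A.~Taylor, The algebraic surfaces on
which the classical Phragm\'en-Lindel\"of theorem holds, Math. Z. \textbf{253}
(2006), 387--417.

\bibitem{DC} E.~De Giorgi, L.~Cattabriga, Una dimostrazione diretta
dell'esistenza di soluzioni analitiche nel piano reale di equazioni a derivate
parziali a coefficienti costanti, Boll. Un. Mat. Ital. (4) \textbf{4} (1971),
1015--1027.

\bibitem{H58} L.~H\"ormander, On the division of distributions by polynomials,
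Ark. Mat. \textbf{3} (1958), 555--568.

\bibitem{H73} L.~H\"ormander, On the existence of real analytic solutions of
partial differential equations with constant coefficients, Invent. Math.
\textbf{21} (1973), 151--182.

\bibitem{H2} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential
Operators II}, Springer, Berlin, 1983.

\bibitem{Ki} C.~O.~Kiselman, The partial Legendre transformation for
plurisubharmonic functions, Invent. Math. \textbf{49} (1978), 137--148.

\bibitem{MTV90} R.~Meise, B.~A.~Taylor, D.~Vogt, Characterization of the linear
partial differential operators with constant coefficients that admit a continuous
linear right inverse, Ann. Inst. Fourier (Grenoble) \textbf{40} (1990), 619--655.

\bibitem{MTV98} R.~Meise, B.~A.~Taylor, D.~Vogt, Phragm\'en-Lindel\"of principles
on algebraic varieties, J. Amer. Math. Soc. \textbf{11} (1998), 1--39.

\bibitem{Pi} L.~C.~Piccinini, Non surjectivity of the Cauchy-Riemann operator on
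the space of the analytic functions on $\oR^n$. Generalization to the parabolic
operators, Boll. Un. Mat. Ital. (4) \textbf{7} (1973), 12--28.

\bibitem{SW} N.~Sibony, P.-M.~Wong, Some results on global analytic sets, in:
S\'eminaire Lelong-Skoda 1978/79, Lecture Notes in Math. \textbf{822}, Springer,
Berlin, 1980, 221--237.

\bibitem{S} M.~A.~Soloviev, Inclusion theorems for the Moyal multiplier algebras
of generalized Gelfand-Shilov spaces, arXiv:2007.13627.

\end{thebibliography}

\end{document}
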